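\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\cEnd}{\mathcal{E}nd\,}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}

\begin{document}
\title{The dimension of the Hilbert scheme of space curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
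We determine the dimension of the Hilbert scheme $H_{d,g}$ of locally
Cohen-Macaulay space curves for every degree and genus, together with all the
components of that dimension. Apart from a few known cases, the general curve
of such a component contains an infinitesimal neighborhood of a line and is
planar away from this line. For $d\ge5$, the extremal curves form a largest
component exactly when $g\ge\binom{d-3}{2}-4d+11$. For fixed genus the
dimension grows like $d^{5/2}$. We also find the leading term of the dimension,
as $g\to-\infty$, for curves in any projective space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we find the number of parameters on which a space curve of degree
$d$ and arithmetic genus $g$ can depend, that is, the dimension of the Hilbert
scheme $H_{d,g}$ of locally Cohen-Macaulay curves in $\PP^3$. Hartshorne
\cite{H1} determined when this scheme is non-empty, and Martin-Deschamps and
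Perrin \cite{MDP2} showed that it is almost never irreducible or reduced.
Finding its dimension is one of the basic aims of the classification of space
curves (see, e.g., \cite{P}). To our knowledge, the answer was known only where
all components have been listed, namely for $d\le4$ (\cite{N}, \cite{NS}) and
for $g\ge\binom{d-3}{2}-1$ (see \cite{H2}). The same question for the Chow
variety, which ignores scheme structures, was settled by Eisenbud and Harris
\cite{EH}.

There is a natural candidate for the largest component. The curves with the
largest cohomology, called extremal, give a component of dimension
$\frac32d(d-3)+9-2g$. Guided by the expectation that large cohomology leads to
large families, Chiarli, Greco, and Nagel \cite{CGN} found two more components,
of dimension $\frac32d(d-5)+19-2g$, for $d\ge7$ and $g<0$. On the other hand,
the thick $4$-lines of Nollet and Schlesinger \cite{NS} depend on $9-3g$
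parameters, so they overtake the extremal quartics when $g<-6$.

We show that extremal curves and thick $4$-lines belong to a sequence of
families which accounts for the dimension of $H_{d,g}$. For $m\ge1$ put
\[
q_m=d-\binom{m+1}{2},\qquad \chi_m=md+1-g-\frac{m(m+1)(m+5)}{6},
\]
and
\begin{align*}
A_m&=4+(m+1)\chi_m+\frac m2(q_m-1)(q_m-4)+q_m(q_m-1),\\
B_m&=4+(m+1)\chi_m-q_m^2 .
\end{align*}
Let $\delta_m=\max\{A_m,B_m\}$ if $q_m\ge2$, and $\delta_m=B_m$ if $q_m=1$.
Our main result (Theorem \ref{main}) says that
\[
\dim H_{d,g}=\max\Bigl\{\delta_m \Bigm| m\ge1,\ \tbinom{m+1}{2}<d\Bigr\}
\]
whenever $d\ge3$ and $g\le\binom{d-2}{2}-2$, and it lists the components of
this dimension. The few other pairs $(d,g)$ are well understood (\S2.2). The
proof needs no classification of components or of multiple structures. It rests
on the observation that a curve whose ideal vanishes to order at most $m$ along
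each component is determined by a sheaf on $\PP^2$ together with $m+1$
sections.

The sections are arranged as follows.

Section \ref{prel} fixes notation and treats general projections. In Section
\ref{fam} we construct families $\cP_m$ and $\cT_m$ of dimensions $A_m$ and
$B_m$, and we give a criterion for a curve to lie in $\cP_m$.

In Section \ref{count} we turn the observation above into a bound for the
dimension of a family in terms of a vector bundle on $\PP^1$. In Section
\ref{bounds} we apply it to the curves that lie in none of the families
$\cP_m$, $\cT_m$.

Section \ref{hilb} contains the main theorem and its consequences, and a result
on curves in $\PP^n$.

\section{Notation and preliminary results}\label{prel}

\noindent{\bf 2.1. Conventions}

\begin{itemize}
\item $K$ is an algebraically closed field of characteristic zero, and
$x,y,z,w$ are coordinates on $\PP^3$.
\item A curve is a closed subscheme of pure dimension one without embedded
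points. A pure sheaf is a coherent sheaf of pure dimension one; its degree is
the leading coefficient of its Hilbert polynomial.
\item The \emph{order} of a curve $C$ along a component $Z$ of $C_{red}$ is the
largest $n$ with $\cI_C\subseteq\cI_Z^n$ at the generic point of $Z$. The order
of $C$ is the largest of these numbers.
\item A family is a constructible subset of $H_{d,g}$. To bound its dimension
we may assume it irreducible and pass to a dense open subset. We do so without
mention in order to make discrete invariants constant.
\item $\binom n2=0$ for $n<2$.
\end{itemize}

\medskip
\noindent{\bf 2.2. Curves of large genus and extremal curves}
\medskip

Plane curves of degree $d\ge2$ depend on $\frac12d(d+3)+3$ parameters. For
$d=2$ the Hilbert scheme is irreducible, of dimension $8$ if $g=0,-1$ and
$5-2g$ if $g\le-2$. A non-planar curve satisfies $g\le\binom{d-2}{2}$ by
\cite{H1}. If $d\ge3$ and $g=\binom{d-2}{2}$, then $H_{d,g}$ is irreducible of
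dimension $\max\{4d,\binom{d+1}{2}+5\}$. If $d\ge 3$ and $g=\binom{d-2}{2}-1$,
it has dimension $\binom{d+1}{2}+6$, and it is irreducible except for $d=4,5$,
when there are two components. See \cite{MDP2} and the survey \cite{H2}.

\emph{From now on we assume $d\ge3$ and $g\le\binom{d-2}{2}-2$.}

The extremal curves are those that maximize $h^1(\cI_C(j))$ for all $j$
(\cite{MDP1}). By \cite{MDP2}, they are the curves with a planar subcurve of
degree $d-1$, and the closure of their family is a component of $H_{d,g}$ of
dimension
\begin{equation}\label{A1}
A_1=\tfrac32d(d-3)+9-2g\ \ge\ 4d+\tbinom{d-3}{2}+1 .
\end{equation}

\medskip
\noindent{\bf 2.3. General projections}
\medskip

Let $p=(y:z:w)$ be the projection from $o=(1:0:0:0)$ to $\PP^2$, and let
$\pi=(z:w)$ be the projection to $\PP^1$.

\begin{lemma}\label{coord}
For a curve $C$ and general coordinates we have:
\begin{itemize}
\item[(a)] $C$ does not meet the line $z=w=0$;
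\item[(b)] $p$ maps $C_{red}$ birationally onto its image;
\item[(c)] if $C$ has order $n$ along a component $W$, then the fiber of $C$
over the generic point of $p(W)$ has length $n$.
\end{itemize}
If $L\subseteq C$ is a line, the same holds for general coordinates with
$L=\{x=y=0\}$.
\end{lemma}

\begin{proof}
Parts (a) and (b) are standard. For (c), let $R$ be the local ring of $\PP^3$
at the generic point of $W$, and let $\phi\in\cI_CR$ have order $n$. The
equation $f$ of the cone over $W$ with vertex $o$ is a regular parameter of
$R$. Its initial form corresponds to the plane spanned by $o$ and the generic
tangent line of $W$. So, for general $o$, it is none of the finitely many
linear factors of the initial form of $\phi$. Then $R/(\phi,f)$ has length $n$,
and so has $R/(\cI_CR,f)$.

Conditions (b) and (c) depend only on $o$. Given $L$, choose $o$ first, let
$y=0$ be the plane through $o$ and $L$, and take for $z,w$ general linear forms
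vanishing at $o$.
\end{proof}

These conditions are constructible. Hence we may assume that they hold in the
same coordinates for all curves of a family.

Let $\Lambda$ be the local ring of $\PP^2$ at the generic point of $p(W)$, let
$f$ be a uniformizer, and set $w=1$. By (b), the ideal of $W$ in $\Lambda[x]$
has the form $\fp=(f,x-\xi)$, and the ideal $\fq$ of $C$ is $\fp$-primary. The
ideals $\fq$ determine $C$. By (c) and Nakayama's lemma, $\fq$ contains a monic
polynomial of degree $n$. Division by it gives, for all $m\ge n$,
\begin{equation}\label{division}
\Lambda[x]=\Lambda[x]_{\le m-1}+\fq,\qquad
\fq=(\fq\cap\Lambda[x]_{\le m})\,\Lambda[x].
\end{equation}

\medskip
\noindent{\bf 2.4. Splitting types}
\medskip

Let $G$ be a pure sheaf of degree $q$ whose support misses the line $z=w=0$.
Write
\[
E=\pi_*G=\bigoplus_{i=1}^q\cO_{\PP^1}(a_i),\qquad a_1\ge\dots\ge a_q .
\]
Multiplication by $y$ is a map $\theta:E\to E(1)$, and the pair $(E,\theta)$
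determines $p_*G$ (cf.\ \cite{BNR}). Let $u(E)$ be the number of pairs $(i,j)$
with $a_i\ge a_j+2$. Then
\begin{equation}\label{u}
h^0(\cEnd E(1))-h^0(\cEnd E)=q^2-u(E).
\end{equation}
For $G=\cO_C$ the $a_i$ form, up to sign, Schlesinger's spectrum of $C$
\cite{Sc}. The next lemma is the usual connectedness property of a spectrum.

\begin{lemma}\label{split}
Assume that $G$ is generated by global sections at the generic points of its
support, and let $k$ be the number of $i$ with $a_i\le0$. Then:
\begin{itemize}
\item[(i)] if $-n<0$ occurs among the $a_i$, then so do $0,-1,\dots,-n$;
\item[(ii)] $h^1(E)\le\binom{k-1}{2}$, and for $k\ge3$ equality holds only if
the non-positive $a_i$ are $0,-1,\dots,1-k$;
\item[(iii)] there are at least $h^1(E)$ pairs $(i,j)$ with
$0\ge a_i\ge a_j+2$. In particular, $u(E)\ge h^1(E)$.
\end{itemize}
\end{lemma}

\begin{proof}
If $c\le0$ does not occur, then $\bigoplus_{a_i>c}\cO(a_i)$ is stable under
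multiplication by $x$ and $y$ and contains all global sections. So it equals
$E$. This proves (i). The rest follows from (i) and
$h^1(E)=\sum_{a_j\le-2}(-a_j-1)$.
\end{proof}

\section{Two families of curves containing a multiple line}\label{fam}

Let $L=\{x=y=0\}$, and let $C\in H_{d,g}$ satisfy $\cI_C\subseteq\cI_L^m$. The
sheaf
\begin{equation}\label{G}
G=(\cI_L^m/\cI_C)(m)
\end{equation}
is pure or zero. It has degree $q_m$ and Euler characteristic $\chi_m$, and it
is generated by the sections $v_i=x^iy^{m-i}$, $0\le i\le m$. We put
\[
b_m=\chi_m+\tfrac12(q_m-1)(q_m-4)-1 .
\]

Suppose $q_m\ge2$. Let $H\supset L$ be a plane, say $H=\{x=0\}$, and let
$P\subset H$ be a curve of degree $q_m-1$ with equation $F$. We denote by
$Y=Y(L,H,P)$ the curve with ideal
\[
I_Y=x\,(x,y)^{m-1}+(y^mF).
\]
Thus $(\cI_L^m/\cI_Y)(m)\cong\cO_P$. The Hilbert-Burch matrix of $I_Y$ has
non-zero entries $\pm x,\pm y,\pm yF$, all of which vanish on $L$. Hence
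\begin{equation}\label{conormal}
\cI_Y(m)\otimes\cO_L\cong\cO_L^{\,m}\oplus\cO_L(1-q_m).
\end{equation}

\begin{definition}
(i) If $q_m\ge2$ and $b_m\ge0$, then $\cP_m$ is the family of curves $C$ such
that $\cI_C(m)$ is the kernel of a surjection $\cI_Y(m)\to\cO_L(b_m)$ for some
$Y=Y(L,H,P)$.

(ii) If $1\le q_m\le m$, then $\cT_m$ is the family of curves $C\in H_{d,g}$
with $\cI_L^{m+1}\subseteq\cI_C\subseteq\cI_L^m$ for some line $L$.

In all other cases these families are taken to be empty.
\end{definition}

In (i) the sheaf $G$ is an extension of $\cO_P$ by $\cO_L(b_m)$. So $C$ is a
curve, and it lies in $H_{d,g}$ by the choice of $b_m$. This way of building
multiple structures is standard (see \cite{BF}). The curves in $\cP_1$ are
extremal, and for $d=4$ the family $\cT_2$ is that of \cite{NS}, Proposition
2.1.

\begin{proposition}\label{dims}
\begin{itemize}
\item[(i)] $\dim\cP_m\le A_m$. If $q_m\ge2$ and $b_m\ge1$, then $\cP_m$ is
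irreducible of dimension $A_m$.
\item[(ii)] If $1\le q_m\le m$, then $\cT_m$ is non-empty if and only if
$\chi_m\ge q_m$. In this case it is irreducible of dimension $B_m$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $q=q_m$ and $b=b_m$.

(i) Let $b\ge0$. By \eqref{conormal}, the data $L,H,P$ and a surjection up to
scalar form a non-empty irreducible variety of dimension
\[
4+1+\tfrac12(q-1)(q+2)+m(b+1)+(b+q)-1=A_m .
\]
Given $C$, there are finitely many choices for $L$. If $b\ge1$, then
$\cO_L(b-1)$ is the subsheaf of $G(-1)$ generated by its global sections. So
$C$ and $L$ determine the other data.

(ii) For fixed $L$, the curves correspond to the locally free quotients of
$\cO_L^{m+1}$ of rank $q$ and degree $\chi_m-q$. These exist if and only if
$\chi_m\ge q$, and they form an irreducible variety of dimension
$(m+1)(\chi_m-q)+q(m+1-q)=B_m-4$ (see \cite{St}).
\end{proof}

We will recognize the curves $Y(L,H,P)$ as follows.

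\begin{lemma}\label{recognize}
Let $G$ be as in \eqref{G}, with $q_m\ge2$. Let $G'\subset G$ be a subsheaf of
degree one such that $G/G'$ is pure and $\cI_LG\ne\cI_LG'$. Assume that the
images of the $v_i$ in $H^0(G/G')$ span a space of dimension one. Then the
kernel of $\cI_L^m(m)\to G/G'$ is $\cI_Y(m)$ for some $Y=Y(L,H,P)$.
\end{lemma}

\begin{proof}
There are a section $s$ of $G$ and a functional $\lambda\ne0$ on $K[x,y]_m$
with $\phi\equiv\lambda(\phi)s$ modulo $G'$ for all $\phi\in K[x,y]_m$. For
$\psi\in K[x,y]_{m-1}$, the identity $x(y\psi)=y(x\psi)$ gives
\[
\bigl(\lambda(y\psi)\,x-\lambda(x\psi)\,y\bigr)s\equiv0 \pmod{\cI_LG'} .
\]
So some non-zero linear form in $x,y$ kills $s$ modulo $\cI_LG'$. Not all of
them do, since $\cI_LG\ne\cI_LG'$. After a change of $x,y$ we have $xs\equiv0$
and $ys\not\equiv0$, whence $\lambda(x\psi)=0$ for all $\psi$. Thus $G/G'$ is a
pure quotient of $(\cI_L^m/\cI_H\cI_L^{m-1})(m)=\cO_H$, where $H=\{x=0\}$.
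Such a quotient is $\cO_P$ for a curve $P\subset H$.
\end{proof}

We close the section with some identities, all obtained by expanding the
definitions. We have
\begin{equation}\label{AB}
A_m-B_m=
\begin{cases}6-m&\text{if }q_m=2,\\ 15-m&\text{if }q_m=3,\end{cases}
\qquad A_m>B_m\ \text{ if }q_m\ge4 .
\end{equation}
Now let $m\ge2$ and $q=q_m\ge0$, and put $\kappa_m=\frac12m(m^2-2m+3)$. From
$q_{m-1}=q+m$ and $\chi_{m-1}=\chi_m-q+m$ we get
\begin{align}
A_{m-1}-A_m&=m^2q+\kappa_m-1-b_m,\label{diffA}\\
b_{m-1}-b_m&=(m-1)q+\tfrac12m(m-3).\label{diffb}
\end{align}
Setting $\Phi_m=4+q^2+m\chi_m+\frac12(m-1)(q-1)(q-2)$, we also get
\begin{equation}\label{Phi}
A_{m-1}-\Phi_m=(m^2-m)q+m-1+\kappa_m>q .
\end{equation}

\section{Counting parameters on a general projection}\label{count}

Let $V$ be a family, and let $\cJ$ be a fixed ideal sheaf that contains $\cI_C$
for all $C\in V$. Fix an integer $n$ and put $G_C=(\cJ/\cI_C)(n)$.

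\begin{definition}
A set of $N$ forms in $H^0(\cJ(n))$ is a \emph{frame} for $V$ if, for each
$C\in V$, the map $\cO_{\PP^2}^N\to p_*G_C$ is onto outside a finite set, and
its kernel determines $C$ among the members of $V$.
\end{definition}

\begin{lemma}\label{frame}
Assume that the curves of $V$ have order at most $m$. Let $v_0,\dots,v_m$ be
forms in $H^0(\cJ(n))$ that are a basis of $\cJ\cap\Lambda[x]_{\le m}$ for the
ring $\Lambda$ of each component of each $C\in V$. Then they are a frame. In
particular, this applies to $\cJ=\cI_L^m$ and $v_i=x^iy^{m-i}$.
\end{lemma}

\begin{proof}
As $\fq\subseteq\cJ$, the first equality in \eqref{division} shows that the
$v_i$ generate $\cJ/\fq$ over $\Lambda$. Their module of relations is
$\fq\cap\Lambda[x]_{\le m}$, which determines $\fq$ by the second equality.
\end{proof}

The following count is in the spirit of the study of line bundles on plane
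curves by splitting type (cf.\ \cite{LV}).

\begin{proposition}\label{basic}
Assume that $V$ has a frame of $N$ forms and that $\pi_*G_C\cong E$, of rank
$q$, for all $C\in V$. Let $\Sigma\subseteq H^0(\cEnd E(1))$ be a closed
$\Aut(E)$-invariant subset containing the maps $\theta$ of all $G_C$. Then
\begin{equation}\label{fine}
\dim V\le\sigma+N\,h^0(E),\qquad\text{where }\sigma=\dim\Sigma-h^0(\cEnd E).
\end{equation}
In particular,
\begin{equation}\label{crude}
\dim V\le q^2+N\chi(E)+\tfrac12(N-1)(q-1)(q-2).
\end{equation}
\end{proposition}

\begin{proof}
The pairs consisting of $C\in V$ and an isomorphism $\pi_*G_C\cong E$ form a
variety $\widetilde V$ of dimension $\dim V+h^0(\cEnd E)$. The map $\theta$ and
the frame define a morphism
\begin{equation}\label{inj}
\widetilde V\to\Sigma\times H^0(E)^N .
\end{equation}
It is injective. Indeed, an image point determines the kernel of
$\cO_{\PP^2}^N\to p_*G_C$, hence $C$. Moreover, an automorphism of $E$ that
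commutes with $\theta$ and fixes the $N$ sections is generically the identity,
hence is the identity. This proves \eqref{fine}.

Taking for $\Sigma$ the whole space, \eqref{u} gives
$\dim V\le q^2-u(E)+N(\chi(E)+h^1(E))$. Now \eqref{crude} follows from Lemma
\ref{split}.
\end{proof}

If the support of $G_C$ contains $L=\{x=y=0\}$, then $\det\theta=0$. The next
lemma measures what this saves.

\begin{lemma}\label{singular}
Let $E$ have rank $q\ge1$.
\begin{itemize}
\item[(i)] If $\Sigma=\{\det\theta=0\}$, then $\sigma\le q^2-u(E)-2$ and
$\sigma\le q^2-q-1$.
\item[(ii)] If $q=3$ and $\Sigma=\{\operatorname{rank}\theta\le1\}$, then
$\sigma\le3$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The cone $\Sigma$ meets the plane $\langle z,w\rangle\cdot\mathrm{id}$ only
at $0$. So it has codimension at least two, and the first bound follows from
\eqref{u}.

For the second bound, note that $\sigma$ is the dimension of the stack
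$[\Sigma/\Aut E]$. Given $\theta\in\Sigma$, let $M\subseteq\ker\theta$ be a
line subbundle of maximal degree $c$, and let $(E'',\theta'')$ be the quotient
of $(E,\theta)$ by $(M,0)$. The groups $\Ext^i((E'',\theta''),(M,0))$ are the
hypercohomology groups of the complex
\[
\mathcal{H}om(E'',M)\to\mathcal{H}om(E'',M)(1),\qquad\phi\mapsto\phi\theta'',
\]
whose Euler characteristic is $1-q$.

We claim that $\Ext^2=0$. By Serre duality, its dual consists of the maps
$M(3)\to\ker\theta''$. A non-zero such map gives a line subbundle
$M'\subseteq\ker\theta''$ of degree at least $c+3$. Let $E_2\subseteq E$ be the
preimage of $M'$. On $E_2$ the map $\theta$ factors through a map $M'\to M(1)$,
which must be zero. So $E_2\subseteq\ker\theta$. But $E_2$ has rank two and
degree at least $2c+3$, so it has a line subbundle of degree greater than $c$,
a contradiction.

Hence $\dim\Ext^1-\dim\Hom=q-1$. By \eqref{u}, the stack of all pairs
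$(E'',\theta'')$ of rank $q-1$ has dimension at most $(q-1)^2$, and that of the
pairs $(M,0)$ has dimension $-1$. So the stack of extensions with $\Ext^2=0$
has dimension at most $(q-1)^2-1+(q-1)=q^2-q-1$. Forgetting $M$ is a
representable morphism whose image contains $[\Sigma/\Aut E]$, and the bound
follows.

(ii) Evaluation at the point $w=0$ maps $\Sigma$ to the $5$-dimensional variety
of $3\times3$ matrices of rank at most one. The fiber over $0$ consists of the
maps $w\phi$ with $\phi\in H^0(\cEnd E)$ of rank at most one. These $\phi$ form
a cone that meets the $3$-dimensional space of diagonal matrices in dimension
one, so it has codimension at least two. As every component of $\Sigma$
contains $0$, we get $\dim\Sigma\le5+h^0(\cEnd E)-2$.
\end{proof}

\section{Families of curves of given order}\label{bounds}

In this section we show that all curves outside the families of Section
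\ref{fam} depend on fewer parameters. We start with the curves of order one.

\begin{proposition}\label{order1}
The curves of order one that are not in $\cP_1$ form a family of dimension less
than $A_1$.
\end{proposition}

\begin{proof}
\underline{Case 1}. $C$ is reduced. This case is classical (cf.\ \cite{EH}).
An integral curve $Z$ of degree $e$ and geometric genus $\gamma$ is determined
by $p(Z)$ and by the section $x$ of $\cO(1)$ on the normalization. The plane
curves $p(Z)$ depend on at most $3e+\gamma-1$ parameters (see \cite{Ha}). If
$Z$ is not planar, then $\gamma\le\frac14(e-2)^2$ by Castelnuovo's bound. By
Riemann-Roch and Clifford's theorem, $Z$ then depends on at most
\[
3e+\gamma-1+\max\{e+1-\gamma,\ \tfrac e2+1\}\le4e+\tbinom{e-3}{2}
\]
parameters. Planar curves depend on $4e+\binom{e-2}{2}$ parameters. Our curve
$C$ is not planar, and $\sum\binom{e_i-2}{2}\le\binom{d-3}{2}$ for each
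partition of $d$ with at least two parts. So the dimension is at most
$4d+\binom{d-3}{2}$, which is less than $A_1$ by \eqref{A1}.

\underline{Case 2}. $C$ is not reduced. By Lemma \ref{coord}, $p$ embeds $C$
outside a finite set. So its image $D$ is a non-reduced plane curve of degree
$d$, and $\cO_D\subseteq p_*\cO_C$ has colength $n=\binom{d-1}{2}-g$. By
duality on $D$, this inclusion is equivalent to a subscheme $\Delta\subset D$
of length $n$, with the same support as $p_*\cO_C/\cO_D$ (cf.\ \cite{PT},
Appendix B). By \eqref{division}, $C$ is determined by $D$, $\Delta$, and the
section $x\in H^0(p_*\cO_C(1))$. We count these three choices.

Non-reduced plane curves depend on $2+\frac12(d-2)(d+1)$ parameters. Outside a
subset of smaller dimension, $D$ consists of a double line and a smooth curve
transversal to it.

By Brian\c con \cite{B}, the subschemes of length $l$ supported at a given
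point of $\PP^2$ depend on $l-1$ parameters. So $\Delta$ depends on at most $n$
parameters, and on fewer if it contains a singular point of $D_{red}$.

Let $a_i$ be the splitting type of $\pi_*\cO_C$. If $a_2\ge0$, then
$a_i\ge2-i$ for $i\ge3$ by Lemma \ref{split}(i). Otherwise $a_1=0$ and
$a_2=-1$. Then $h^0(\cO_C(1))\ge4$ forces $a_3=-1$, and again $a_i\ge2-i$ for
$i\ge3$. Hence $h^1(\cO_C(1))\le\binom{d-3}{2}$.

Altogether the dimension is at most
\[
2+\tfrac12(d-2)(d+1)+n+\Bigl(d+1-g+\tbinom{d-3}{2}\Bigr)=A_1 .
\]
Outside a family of dimension less than $A_1$, the curve $D$ is as described
above and $\Delta$ misses the singular points of $D_{red}$. Then
$p:C_{red}\to D_{red}$ is an isomorphism. So $h^0(\cO_{C_{red}}(1))=3$, and
$C_{red}$ is a planar curve of degree $d-1$. Since $\cI_{C_{red}}/\cI_C$ is a
line bundle on a line of $C_{red}$, we get $C\in\cP_1$.
\end{proof}

The curves of order $m\ge2$ fall into three classes, which we treat in turn.

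\begin{proposition}\label{nonline}
Let $m\ge2$. Consider the curves of order $m$ that have order $m$ along a
component $Z$ of degree $e\ge2$. If there are any, then $q_m\ge3$, and they
form a family of dimension less than $A_m$.
\end{proposition}

\begin{proof}
Put $t=\binom{m+1}{2}$ and $\epsilon=e-1$. As in Case 1 above, $Z$ depends on
at most $\frac12e(e+3)+e+1$ parameters. Fix $Z$, and let $\cJ=\cI_Z^{(m)}$ be
the symbolic power. The sheaf $G=(\cJ/\cI_C)(em)$ has degree $k=d-et\ge0$. Thus
$q_m=k+\epsilon t\ge3$.

We construct a frame from a monoid surface through $Z$. Let $f$ be the equation
of $p(Z)$, and let $\mathcal A\subseteq\cO_{\PP^2}$ be the preimage of the
conductor of $\cO_{p(Z)}\subseteq p_*\cO_Z$. The exact sequence
\[
0\to\cO_{\PP^2}(-3)\to\mathcal A(e-3)\to p_*\omega_Z\to0
\]
and $h^1(\omega_Z)=1$ give $H^1(\mathcal A(e-3))=0$. So $\mathcal A$ is
$(e-2)$-regular, and some $h\in H^0(\mathcal A(e-2))$ vanishes on no component
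of $p(C)$. As $h$ lies in the conductor, there is a form $h'\in K[y,z,w]$ such
that $M=xh-h'$, of degree $e-1$, vanishes on $Z$. Along $Z$ we have
$\fp=(f,M)$, and along the other components $f$ is a unit. Hence the forms
$f^{m-i}(wM)^i$, $0\le i\le m$, are a frame by Lemma \ref{frame}.

The monomials $f^iM^j$ with $i+j=n$ embed $\bigoplus\cO_Z(-ie-j(e-1))$ in
$\cI_Z^{(n)}/\cI_Z^{(n+1)}$, with a cokernel of finite length. Summing over
$n<m$ and using $\chi(\cO_Z)\ge-\frac12e(e-3)$, we get
\[
\chi(G)\le 1-g+emk+\tfrac12te(e-3)+\tfrac13t(m-1)e(2e-1).
\]
By \eqref{crude}, our family has dimension at most
\[
\tfrac12e(e+3)+e+1+k^2+(m+1)\chi(G)+\tfrac m2(k-1)(k-2).
\]
Insert the bound for $\chi(G)$ and subtract the result from $A_m$. This gives
\[
(m\epsilon t-m-1)\,k+\alpha\epsilon^2-\beta\epsilon+\gamma,
\]
where
\begin{gather*}
\alpha=\tfrac1{12}t(m+1)(3m^2-2m+2)-\tfrac12,\\
\beta=\tfrac12\bigl((2m-1)t+7\bigr),\qquad \gamma=\tfrac13(m^2-1)t+m .
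\end{gather*}
The coefficient of $k$ is positive. For $m=2$ the remaining terms are
$7\epsilon^2-8\epsilon+5>0$. For $m\ge3$ we have $\alpha\ge2mt-\frac12>\beta$.
So the difference is positive.
\end{proof}

\begin{proposition}\label{fat}
Let $m\ge2$. Consider the curves of order $m$ such that each component of order
$m$ is a line $L$ with $\cI_C=\cI_L^m$ at its generic point. They form a family
of dimension less than $A_{m-1}$.
\end{proposition}

\begin{proof}
Fix one such line $L$, and let $G$ be as in \eqref{G}. Its support does not
contain $L$. We claim that the $m$ forms $v_0,\dots,v_{m-1}$ are a frame.

Along each component $W\ne L$ they are a basis of $\Lambda[x]_{\le m-1}$. So
they generate $G$ there, and their relations are
$\fq\cap\Lambda[x]_{\le m-1}$. If the order along $W$ is less than $m$, these
relations generate $\fq$, an ideal of height two. Otherwise $\fq=\fp^m$, and
they generate $f\fp^{m-1}$. This ideal has height one, and it determines $\fp$
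because $m\ge2$. The claim follows.

By \eqref{crude}, with four more parameters for $L$, the dimension is at most
$\Phi_m$. Now apply \eqref{Phi}.
\end{proof}

\begin{proposition}\label{line}
Let $m\ge2$. Consider the curves of order $m$, not in $\cP_m\cup\cT_m$, that
contain a line $L$ with $\cI_C\subsetneq\cI_L^m$ at its generic point. If there
are any, then $q_m\ge2$, and they form a family of dimension less than
$\max\{A_{m-1},A_m\}$.
\end{proposition}

\begin{proof}
Let $V$ be a family of such curves with $L$ fixed, and put $\rho=4+\dim V$. We
must bound $\rho$. Let $G$ be as in \eqref{G}, and use the notation of \S2.4
and Lemma \ref{split}. Write $q=q_m$, $\chi=\chi_m$, and $h^i=h^i(E)$.

The support of $G$ contains $L$, so $\det\theta=0$. As $C\notin\cT_m$, we have
$\cI_LG\ne0$, whence $q\ge2$. By Lemma \ref{frame} and \eqref{fine},
\begin{equation}\label{start}
\rho\le4+\sigma+(m+1)(\chi+h^1),
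\end{equation}
where $\sigma$ satisfies the bounds of Lemma \ref{singular}(i). Note that
$h^1>0$ implies $k\ge3$. We distinguish four cases.

\smallskip
\underline{Case 1}. Either $h^0=1$, or $h^1>0$ and $a_1\le2$. Then
\[
h^0+(m-1)h^1\le q+(m-1)\tbinom{q-1}{2}.
\]
This is clear if $h^0=1$. In the other case it follows from $h^0\le q+2(q-k)$
and $h^1\le\binom{k-1}{2}\le\binom{q-1}{2}-2(q-k)$. Since $\sigma\le q^2-h^1$,
we obtain from \eqref{start} and \eqref{Phi}
\[
\rho\le4+q^2+m\chi+h^0+(m-1)h^1\le\Phi_m+q<A_{m-1}.
\]

\smallskip
\underline{Case 2}. $h^1>0$ and $a_1\ge3$. Then $3\le k\le q-1$. The pairs
$(1,j)$ with $a_j\le0$, together with those of Lemma \ref{split}(iii), give
$u(E)\ge h^1+k$. Put $n=q-1-k$ and $l=\binom{q-2}{2}-h^1$. By Lemma
\ref{split}(ii), $l\ge2n\ge0$. From \eqref{start} and $\sigma\le q^2-u(E)-2$ we
get
\[
\rho-A_m\le n-1-m(l-1),
\]
which is negative if $l\ge1$.

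So assume $l=0$. Then $E=\cO(b)\oplus\cO\oplus\cO(-1)\oplus\dots\oplus\cO(2-q)$
with $b=b_m\ge3$. The first summand is stable under $x$ and $y$. Thus it
defines a subsheaf $G'\cong\cO_{L'}(b)$ of $G$, where $L'$ is a line. The
quotient $G/G'$ is pure and globally generated, with $h^0(G/G')=1$. So it is
the structure sheaf of a curve of degree $q-1\ge3$, and it is not killed by
$\cI_L$. By Lemma \ref{recognize}, $\cI_C(m)$ is the kernel of a surjection
$\cI_Y(m)\to\cO_{L'}(b)$, where $Y=Y(L,H,P)$. Since $C\notin\cP_m$, we have
$L'\ne L$, and therefore $L\subseteq P$.

Now repeat the count of Proposition \ref{dims}(i). The line $L'$ adds at most
four parameters, and the condition $L\subseteq P$ removes $q$. The generators
$x^m$ and $x^{m-1}y$ of $I_Y$ satisfy a relation with coefficients $y$ and
$-x$, not both zero on $L'$. So the image of one of them in $H^0(\cO_{L'}(b))$
determines the image of the other, which removes $b+1\ge4$ parameters. Hence
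$\rho\le A_m-q$.

\smallskip
\underline{Case 3}. $h^1=0$ and $q\ge4$. From $\sigma\le q^2-q-1$ we get
\[
\rho\le A_m-1-\tfrac m2(q-1)(q-4)<A_m .
\]

\smallskip
\underline{Case 4}. $h^1=0$, $h^0=\chi\ge2$, and $q\in\{2,3\}$. Here
\[
A_m=4+(m+1)\chi+q^2-q-m .
\]
We sharpen \eqref{start} by using the relations $xv_i=yv_{i+1}$.

Let $\eta$ be the generic point of $L$. The ideal $\fq$ at $\eta$ contains a
monic polynomial of degree $m$, so $v_0,\dots,v_{m-1}$ generate $G_\eta$ over
$\Lambda$. Hence $xG_\eta\subseteq yG_\eta$. Also, $y$ is a unit along the
other components. It follows that $\theta\ne0$, and that
$j=\operatorname{rank}\ker\theta$ is the dimension over $K(L)$ of
\[
\overline G=G_\eta/yG_\eta=G_\eta/\cI_LG_\eta .
\]
Thus either $j=1$, or $j=2$ and $q=3$.

We claim that, in general coordinates, $v_0,\dots,v_{j-1}$ generate $p_*G$
outside a finite set. The space $\overline G$ does not depend on the
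coordinates, and it is spanned by the $m$-th powers of the linear forms
vanishing on $L$. So $v_0=y^m$ is non-zero in $\overline G$ for general $y$. If
$j=2$, the map $y\mapsto[y^m]\in\PP(\overline G)$ is not constant, so its
derivative at a general $y$ is not zero. This means that $v_0$ and $v_1$ are
independent in $\overline G$. Nakayama's lemma now gives the claim at $\eta$.
Any other component has multiplicity at most two in the cycle of $C$, hence
order one, so $v_0$ generates there. The claim is proved.

Multiplication by $x$ commutes with $\theta$ and sends $v_i$ to
$\theta v_{i+1}$. By the claim, it is determined by $(\theta,v_0,\dots,v_j)$.
For $i>j$, the equation $\theta v_i=xv_{i-1}$ then determines $v_i$ from
$v_{i-1}$ up to $H^0(\ker\theta)$. As \eqref{inj} is injective, we get
\[
\rho\le4+\sigma+(j+1)\chi+(m-j)\,h^0(\ker\theta).
\]
Moreover $h^0(\ker\theta)\le\chi-1$, because $G$ is globally generated and
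$\theta\ne0$.

If $j=2$, we may take $\sigma\le3$ by Lemma \ref{singular}(ii), and we get
$\rho\le A_m-1$.

If $j=1$, the kernel $G'$ of $y$ on $G$ is a line bundle on $L$, and
$G/G'\subseteq G(1)$ is pure. If $h^0(G')=\chi-1$, then $G'\cong\cO_L(\chi-2)$
with $\chi-2=b_m\ge0$, and Lemma \ref{recognize} gives $C\in\cP_m$, which is
excluded. So $h^0(\ker\theta)\le\chi-2$, and $\sigma\le q^2-q-1$ yields
$\rho\le A_m-(m-1)$.
\end{proof}

\section{The largest components of the Hilbert scheme}\label{hilb}

We can now prove the main result.

\begin{theorem}\label{main}
Assume $d\ge3$ and $g\le\binom{d-2}{2}-2$, and let
$\delta=\max\{\delta_m\mid q_m\ge1\}$. Then:
\begin{itemize}
\item[(a)] $\dim H_{d,g}=\delta$;
\item[(b)] the irreducible components of dimension $\delta$ are, as sets,
exactly the closures of the families $\cP_m$ with $q_m\ge2$ and $A_m=\delta$,
and of the families $\cT_m$ with $q_m\ge1$ and $B_m=\delta$.
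\end{itemize}
\end{theorem}

\begin{proof}
If some curve has order $m\ge2$, then $q_m\ge0$. So $q_{m-1}\ge2$ and
$A_{m-1}\le\delta$. Propositions \ref{order1}--\ref{line} therefore show that
the complement of the union of all $\cP_m$ and $\cT_m$ has dimension less than
$\delta$. By Proposition \ref{dims}, these families have dimension at most
$\delta$. It remains to show that those listed in (b) are irreducible of
dimension $\delta$.

For $m=1$ we have $q_1\ge2$, $b_1=\binom{d-2}{2}-g\ge2$, and $A_1>B_1$, so
Proposition \ref{dims}(i) suffices. Let $m\ge2$ and $\delta_m=\delta$. By
\eqref{AB} we have $A_{m-1}\le\delta_m\le A_m+\max\{0,m-6\}$. So \eqref{diffA}
gives
\begin{equation}\label{blarge}
b_m\ge m^2q_m+\kappa_m-1-\max\{0,m-6\}\ge4q_m .
\end{equation}
Thus Proposition \ref{dims}(i) applies if $q_m\ge2$. If $B_m=\delta$, then
$q_m\le\min\{3,m\}$ by \eqref{AB}. Hence $\chi_m>b_m\ge q_m$, and Proposition
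\ref{dims}(ii) applies.
\end{proof}

\begin{remark}
For small $d$, the dimension of $H_{d,g}$ is the largest entry in the
corresponding column:
\[
\begin{array}{c|ccccc}
d&3&4&5&6&7\\ \hline
\delta_1&9-2g&15-2g&24-2g&36-2g&51-2g\\
\delta_2&&9-3g&16-3g&26-3g&40-3g\\
\delta_3&&&&&27-4g
\end{array}
\]
The first two columns agree with \cite{N} and \cite{NS}.
\end{remark}

\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{main} we have:
\begin{itemize}
\item[(i)] For $d\ge5$, the component of extremal curves has dimension
$\dim H_{d,g}$ if and only if $g\ge\binom{d-3}{2}-4d+11$.
\item[(ii)] Fix $d$, and let $m$ be the largest integer with
$\binom{m+1}{2}<d$. For $g\ll0$ we have $\dim H_{d,g}=\delta_m$. There is
exactly one component of this dimension, except for $d=23$ and $d=123$, when
there are two.
\item[(iii)] Fix $g$. As $d\to\infty$,
\[
\dim H_{d,g}=\tfrac{8}{25}\sqrt{\tfrac25}\;d^{5/2}+O(d^2).
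\]
\end{itemize}
\end{corollary}

\begin{proof}
(i) Put $r=b_2=\binom{d-3}{2}+1-g$. By \eqref{diffA},
$\delta_1-\delta_2=4d-10-r$. So it suffices to show that $r>4d-10$ whenever
$\delta_m=\delta$ for some $m\ge3$. We use \eqref{diffb} and \eqref{blarge}. If
$m=3$, then
\[
r=b_3+2q_3\ge11q_3+8>4q_3+14=4d-10 .
\]
If $m\ge4$, then $b_4\ge b_m\ge37$, and
$r=b_4+5q_4+10>4q_4+30=4d-10$.

(ii) The coefficient of $-g$ in $\delta_m$ is $m+1$. For $q_m\ge2$, \eqref{AB}
shows that $A_m=B_m$ only if $(m,q_m)=(6,2)$ or $(15,3)$. In these cases the
two components differ, because the general curve of $\cP_m$ is not supported on
a line.

(iii) We have $\delta_m=\frac m2\bigl(d-\frac{m^2}{2}\bigr)^2+O(d^2)$,
uniformly in $m\le\sqrt{2d}$. The main term is largest for $m^2=\frac25d$.
\end{proof}

The rate of growth in (ii) has an analogue for the Hilbert scheme
$H_{d,g}(\PP^n)$ of curves in $\PP^n$.

\begin{theorem}
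Fix $n\ge3$ and $d\ge3$. Let $\nu$ be the largest number of minimal generators
of a monomial ideal of colength less than $d$ in $n-1$ variables. Then, as
$g\to-\infty$,
\[
\dim H_{d,g}(\PP^n)=-\nu g+O(1).
\]
\end{theorem}

\begin{proof}
An ideal attaining $\nu$ defines a multiple structure $Y$ of degree less than
$d$ on a line $L$, and $\cI_Y\otimes\cO_L$ is locally free of rank $\nu\ge2$.
The kernels of the surjections $\cI_Y\to\cO_L(b)$ depend on $\nu b+O(1)$
parameters. Adding $d-1-\deg Y$ disjoint lines gives the lower bound.

For the upper bound, the Harder-Narasimhan filtration of $\cO_C$ gives ideals
$\cO=\cI_0\supset\cI_1\supset\dots\supset\cI_t=\cI_C$ such that the sheaves
$G_i=\cI_{i-1}/\cI_i$ are semistable, with increasing slopes
$\chi(G_i)/\deg G_i$. The tangent space of the Quot scheme of $\cI_{i-1}$ at
$G_i$ is $\Hom(\cI_i,G_i)$. So it is enough to show that
\begin{equation}\label{goal}
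\dim\Hom(\cI_i,G_i)\le\nu\,\chi(G_i)+O(1),
\end{equation}
with a constant that depends only on $n$ and $d$.

Let $n_l$ be the integer part of the slope of $G_l$. The sheaves $G_l(-n_l)$
lie in a bounded family (\cite{HL}, Theorem 3.3.7). The number $n_1$ is
bounded: $G_1$ is the structure sheaf of a curve of degree at most $d$, whose
genus is bounded above, and its slope is at most that of an integral subcurve.
Put $F=G_i(-n_i)$. By boundedness, $\dim\Ext^1(G_l,F(n_l))=O(1)$, whence
\[
\dim\Hom(\cI_l,F(n_l))\le\dim\Hom(\cI_{l-1},F(n_l))+O(1).
\]
The restriction of $\cI_{l-1}$ to a general hyperplane is an ideal of colength
less than $d$. Passing to initial ideals shows that it has at most $\nu$
generators at each point. Hence, for all $j$,
\[
\dim\Hom(\cI_{l-1},F(j))\le\dim\Hom(\cI_{l-1},F(j-1))+\nu\deg F .
\]
Applying these two inequalities for $l=i,i-1,\dots,1$, we obtain
\[
\dim\Hom(\cI_i,G_i)\le\nu(n_i-n_1)\deg F+h^0(F(n_1))+O(1),
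\]
which proves \eqref{goal}.
\end{proof}

We do not know an exact formula for $\dim H_{d,g}(\PP^n)$ when $n\ge4$.

\end{document}
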